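\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title[Slow mixing and supercritical sharpness in the Potts model]
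{Surface-order slow mixing and supercritical sharpness in the Potts model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the complete graph, Swendsen--Wang dynamics for the critical Potts model with $q\geq3$ colors
takes exponential time to mix. On the torus $(\Z/L\Z)^d$ with $d\geq3$, the analogous bound
$\tmix\geq\exp(cL^{d-1})$ was known only for very large $q$. We prove it for all $d\geq3$ and $q\geq3$
at any temperature where the order parameters of the pure phases do not form an interval.
This covers every discontinuous transition with countably many pure phases, and it gives an
unconditional result for each $q\geq3$ in high dimensions.
The underlying Peierls estimate needs no hypothesis in the ordered regime. For all $d\geq3$, $q\geq2$ and
$\beta>\beta_c$, we show that Glauber dynamics has $\log\tmix\asymp L^{d-1}$, and that the FK model
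percolates in slabs. The latter proves Pisztora's conjecture $\hat p_c=p_c$ for every integer $q$.
\end{abstract}

\maketitle

\section{Introduction}

The $q$-state Potts model on a finite graph $(V,E)$ at inverse temperature $\beta$ gives each
$\sigma\in\{1,\dots,q\}^V$ a probability proportional to $\exp(\beta\sum_{xy\in E}\one\{\sigma_x=\sigma_y\})$.
We write $\mu_L$ for this measure on the torus $\T_L=(\Z/L\Z)^d$. On $\Z^d$ the model orders above a
critical value $\beta_c(q,d)$. For $q\geq3$ and $d\geq3$ the transition is expected to be discontinuous, as it is in mean field.

If each monochromatic edge is opened independently with probability $p=1-e^{-\beta}$, the resulting set of edges $\omega$ follows
the random cluster (FK) model. Its weights are $p^{|\omega|}(1-p)^{|E|-|\omega|}q^{k(\omega)}$, where $k(\omega)$ is the
number of clusters. Given $\omega$, the clusters carry independent uniform colors~\cite{ES}. One step of
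Swendsen--Wang dynamics~\cite{SW} samples $\omega$ given $\sigma$, and then a new coloring given $\omega$.

This chain moves freely between the $q$ ordered phases, but coexistence of order and disorder can trap it.
Gore and Jerrum~\cite{GJ} discovered this on the complete graph, where they proved $\tmix\geq\exp(c\sqrt n)$ at the critical
point for all $q\geq3$. Their bound was extended to a window of temperatures in~\cite{GSV,BS}, and
Gheissari, Lubetzky and Peres~\cite{GLP} improved it to the correct order $\exp(cn)$.

The complete graph serves in these works as a stand-in for the lattice, where much less is known. Following~\cite{BCF},
Borgs, Chayes and Tetali~\cite{BCT} proved $\log\tmix\asymp L^{d-1}$ on $\T_L$ at $\beta_c$ when $q$ is sufficiently large
in terms of $d$. In the plane, Gheissari and Lubetzky~\cite{GL} covered all $q>4$. These proofs rest on Pirogov--Sinai
theory and on planar duality, respectively, and neither reaches the three-state model in any dimension. Biskup and Chayes~\cite{BC} showed that this model
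does have a first-order transition in high dimensions, but their method gives no lower bound of surface order on the cost of an interface.

We show that such a bound follows from qualitative information on the Gibbs measures. A \emph{pure phase} is a
translation-invariant ergodic Gibbs measure $\nu$ on $\Z^d$. Its order parameter, and the set of all order parameters, are
\[
\theta(\nu)=\frac{q\max_i\nu(\sigma_0=i)-1}{q-1}\,,\qquad
\cT(\beta)=\{\theta(\nu):\nu\text{ is a pure phase at }\beta\}\,.
\]
A single point counts as an interval in what follows.

\begin{maintheorem}\label{thm:sw}
Let $d\geq3$ and $q\geq3$ be integers, and suppose that $\cT(\beta)$ is not an interval. There exist $c,C>0$ and $L_0\in\N$ such that,
for every multiple $L$ of $L_0$, Swendsen--Wang dynamics on $\T_L$ satisfies
\[
\exp(cL^{d-1})\leq\tmix\leq\exp(CL^{d-1})\,.
\]
\end{maintheorem}

At a discontinuous transition one expects exactly $q+1$ pure phases, so that $\cT$ has two points.
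Theorem~\ref{thm:sw} asks for much less: it applies whenever two pure phases have different order parameters, unless every value
in between is taken by yet another pure phase. The mean-field bounds of~\cite{BC} exclude this alternative in high dimensions.

\begin{maincorollary}\label{cor:highd}
For every integer $q\geq3$ there is $d_0(q)$ such that, for each $d\geq d_0(q)$, the conclusion of Theorem~\ref{thm:sw} holds at
a first-order transition point $\beta_t(q,d)$.
\end{maincorollary}

For $\beta>\beta_c$ the phases with different dominant colors are automatically separated from one another, and our method requires no hypothesis.

\begin{maintheorem}\label{thm:glauber}
Let $d\geq3$ and $q\geq2$ be integers, and let $\beta>\beta_c$. There exist $c,C>0$ and $L_0\in\N$ such that, for every multiple $L$ of $L_0$,
single-site heat-bath (Glauber) dynamics on $\T_L$ satisfies $\exp(cL^{d-1})\leq\tmix\leq\exp(CL^{d-1})$.
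\end{maintheorem}

For $q\geq3$, this was available at low temperatures and for large $q$ (see~\cite{BCT}). The obstacle to reaching $\beta_c$
has been a static problem. Let $\phi^0_{\Lambda,p}$ be the FK measure on $\Lambda$ with free boundary conditions, let $p_c=1-e^{-\beta_c}$, and
let $\mathsf S(K,N)=[-K,K]^{d-2}\times[-N,N]^2$. The \emph{slab threshold} is
\[
\hat p_c=\inf\Big\{p:\ \inf_{N}\ \min_{x\in\mathsf S(K,N)}\phi^0_{\mathsf S(K,N),p}(0\lra x)>0\ \text{ for some }K\Big\}\ \geq\ p_c\,.
\]
Pisztora~\cite{Pis} developed the coarse graining of the supercritical FK model above this threshold, and conjectured that $\hat p_c=p_c$.
This is the supercritical counterpart of the sharpness theorem of~\cite{DRT}. It is due to Grimmett and Marstrand~\cite{GM} for $q=1$,
and to Bodineau~\cite{Bod} for $q=2$, with a shorter proof by Severo~\cite{Sev}. A version for real-valued spin models appears in~\cite{GKPPS}.
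Both \cite{Bod} and~\cite{Sev} start from the positivity of the Ising surface tension, which Lebowitz and Pfister~\cite{LP} derived from a correlation
inequality that has no known Potts analogue. To our knowledge, the conjecture was open for $q\geq3$ outside the perturbative regime of large $q$.

\begin{maintheorem}\label{thm:slab}
For all integers $d\geq3$ and $q\geq2$, we have $\hat p_c=p_c$.
\end{maintheorem}

Consequently, the surface-order large deviations of~\cite{Pis} and the Wulff construction of Cerf and Pisztora~\cite{CP} hold for
the Potts model at all but countably many $\beta>\beta_c$.

Several questions remain. We do not rule out a continuum of pure phases in Theorem~\ref{thm:sw}, nor do we prove discontinuity in low dimensions.
We do not address whether the point $\beta_t\geq\beta_c$ of Corollary~\ref{cor:highd} equals $\beta_c$. Finally, the proofs use reflection positivity, which
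fails for noninteger $q$~\cite{Bis} and is the source of the divisibility condition on $L$.

The proofs go as follows. Gaussian domination~\cite{FSS} shows that a macroscopic change of magnetization across a cube of side $R$
costs at least $cR^{d-2}$. This is the cost of a spin wave, and it cannot be improved when the phases form a continuum, as in the XY model.
However, for $d\geq3$ it diverges with $R$, and that is enough for a Peierls argument at one large fixed scale.

To set up this argument, call a cube of side $2R$ bad if its magnetization is not uniformly close to that of a single pure phase. By the chessboard
estimate~\cite{FILS}, it suffices to bound the probability that all the cubes are bad. Fix a scale $r\ll R$. The variational principle shows that,
outside an event of volume-order cost, most averages at scale $r$ are close to those of pure phases. Gaussian domination, integrated against a Gaussian field,
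shows that most of them are also close to the surrounding average at scale $R$, outside an event of cost $cR^{d-2}$ per cube. Bad cubes therefore
have a weight of at most $\exp(-cR^{d-2})$. If the magnetizations of the pure phases split into two separated sets, then every interface between the two
consists of bad cubes, and its cost is of order $L^{d-1}$.

Chessboard estimates were first applied to the Potts model by Koteck\'y and Shlosman~\cite{KS}, for large $q$. Biskup and Koteck\'y~\cite{BKo} showed
that a small chessboard weight for bad cubes forces a gap in the set of phases; here we use a gap to get an estimate in the converse direction. To pass from
interfaces to slabs we follow the scheme of Severo~\cite{Sev}, which is based on the sprinkling argument of Benjamini and Tassion~\cite{BT}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\geq3$ and $q\geq2$ are integers. Constants $c,C>0$ may depend on $d,q,\beta$ and on parameters already fixed, but not on $L$ or $n$.
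The constants $C_d$ depend only on $d$. Let $\Lambda_n(x)=x+[-n,n]^d$ and $\Lambda_n=\Lambda_n(0)$. We write $\partial\Lambda_n=\{x:\|x\|_\infty=n\}$, and
$E(\Lambda)$ for the set of edges with both ends in $\Lambda$.

We encode the spin at $x$ by the basis vector $S_x=\mathbf e_{\sigma_x}\in\R^q$, and use the Euclidean norm on $\R^q$. The magnetization
of a finite set $B$ is $m_B=|B|^{-1}\sum_{x\in B}S_x$. Let
\[
\cM=\{\nu(S_0):\nu\text{ is a pure phase}\}\,,\qquad m(\theta,i)=\theta\,\mathbf e_i+(1-\theta)(\tfrac1q,\dots,\tfrac1q)\,.
\]

\subsubsection*{The FK model}
For a partition $\xi$ of the boundary of $\Lambda$, let $\phi^\xi_\Lambda$ be the FK measure in which the vertices of each class of $\xi$ are identified.
The superscripts $0$ and $1$ stand for the free and wired partitions. Let $\phi^0,\phi^1$ be the limits on $\Z^d$, and let $\theta^b=\phi^b(0\lra\infty)$.

We use the following facts from~\cite[Chapters 3--5]{Gri}. These measures satisfy the FKG inequality and the domain Markov property, and they increase with $p$ and $\xi$.
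Given all other edges, an edge is open with probability at least $p_-=p/(p+q(1-p))$. Under $\phi^0$ and $\phi^1$ there is at most one infinite cluster.
We have $\theta^0>0$ for $p>p_c$, and $\phi^0=\phi^1$ for all but countably many $p$.

For $0<p<p'<1$ there is $\eps>0$, independent of $\Lambda$, such that
\begin{equation}\label{eq:sprinkle}
\phi^0_{\Lambda,p'}\text{ dominates the law of }\omega\cup\gamma\,,
\end{equation}
where $\omega\sim\phi^0_{\Lambda,p}$ and $\gamma$ is an independent Bernoulli$(\eps)$ bond percolation. Indeed, FKG gives
$\frac{d}{dp}\phi^\xi_\Lambda(\omega(e)=1)\geq\mathrm{Var}(\omega(e))/(p(1-p))\geq c$, so the edge-by-edge monotone coupling has room for $\gamma$.

\subsubsection*{Gibbs measures}
Identify the vertices of $\T_L$ with $[0,L)^d$. Changing the boundary conditions of this cube changes the energy by $O(L^{d-1})$. So for any Gibbs measure $\nu$
and any event $A$ depending on the spins of the cube,
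\begin{equation}\label{eq:rn}
e^{-CL^{d-1}}\mu_L(A)\leq\nu(A)\leq e^{CL^{d-1}}\mu_L(A)\,.
\end{equation}
The same holds with the free measure on the cube in place of $\mu_L$.

Every translation-invariant Gibbs measure is a mixture of pure phases. For a local function $f$ with translates $f_x$, the maximum of $\nu(f)$ over these measures
is the right derivative at $0$ of $t\mapsto\lim_L L^{-d}\log\mu_L[\exp(t\sum_xf_x)]$; see~\cite[Chapters 14--16]{Geo}. By Markov's inequality, for large $L$,
\begin{equation}\label{eq:ld}
\sup_{\nu\text{ pure}}\nu(f)<a\qquad\Longrightarrow\qquad\mu_L\Big(\sum_xf_x\geq aL^d\Big)\leq e^{-cL^d}\,.
\end{equation}

\subsubsection*{Reflection positivity}
For even $L$, the measure $\mu_L\propto\exp(-\frac\beta2\sum_{xy}|S_x-S_y|^2)$ is reflection positive for reflections through midpoints of edges.
We use two consequences; see~\cite{FSS,FILS} or~\cite[Ch.~10]{FV}.

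Let $\Delta$ be the graph Laplacian. Let $G_L$ be the inverse of $-\Delta$ on functions of zero sum, extended by $0$ on constants.
\emph{Gaussian domination} states that, for $f:\T_L\to\R^q$ with $\sum_xf(x)=0$,
\begin{equation}\label{eq:gd}
\mu_L\big[e^{\langle f,S\rangle}\big]\leq e^{\langle f,G_Lf\rangle/(2\beta)}\,.
\end{equation}
As $d\geq3$, the kernel $G_L(x,y)$ converges to the Green function $G(x,y)$ of $-\Delta$ on $\Z^d$.

Next, tile $\T_L$ by a grid of $k^d$ equal cubes, with $k$ even. For each cube $Q$, let $A_Q$ be an event that depends on the spins in $Q$ and is invariant under the coordinate reflections
of $Q$. Let $A_Q^{\rm all}$ be the event that its translates occur in all the cubes. The \emph{chessboard estimate} states that
\begin{equation}\label{eq:chess}
\mu_L\Big(\bigcap_QA_Q\Big)\leq\prod_Q\mu_L(A_Q^{\rm all})^{1/k^d}\,.
\end{equation}

\subsubsection*{Mixing time}
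The mixing time $\tmix$ is the first time at which the worst-case total variation distance from equilibrium is at most $1/4$.
If $(\sigma,\sigma')$ is one step of the stationary chain and $\mu_L(A)\leq\frac12$, then by~\cite[Ch.~7]{LPW},
\begin{equation}\label{eq:cond}
\tmix\geq\frac{\mu_L(A)}{4\,\mathbb P(\sigma\in A,\ \sigma'\notin A)}\,.
\end{equation}
The bound $\tmix\leq\exp(CL^{d-1})$ holds for both dynamics and all $q,\beta$ by~\cite{BCT}, so we only need to prove the lower bounds.
It suffices to do so for large $L$, as $L_0$ may be replaced by a multiple.

\section{A Peierls estimate for separated phases}\label{sec:peierls}

We first locate the set $\cM$. The point to check is that a pure phase cannot contain infinite clusters of two different colors.

\begin{lemma}\label{lem:rays}
Every point of $\cM$ has the form $m(\theta,i)$ with $\theta^0\leq\theta\leq\theta^1$.
\end{lemma}

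\begin{proof}
Let $\nu$ be a pure phase, and open its monochromatic edges independently with probability $p$. The joint law is ergodic; let $\phi$ be its edge marginal.
Put $\Lambda=[0,L)^d$. By~\eqref{eq:rn}, events on $E(\Lambda)$ of $\phi^0_\Lambda$-probability at most $e^{-cL^d}$ have $\phi$-probability tending to $0$.

Let $A$ be a local event that does not depend on the edge $e$. Take the translates $(A_j,e_j)$ inside $\Lambda$ along a sublattice so sparse that no $A_j$
depends on any $e_i$. Under $\phi^0_\Lambda$, given the other edges, the variables $\omega(e_j)$ dominate i.i.d.\ Bernoulli$(p_-)$ variables. Hence, for each $\eps>0$,
\[
\sum_j\one_{A_j}\,(\omega(e_j)-p_-)\geq-\eps L^d
\]
except with probability $e^{-cL^d}$. Taking expectations under $\phi$, and letting $L\to\infty$ and then $\eps\to0$, gives $\phi(A,\,\omega(e)=1)\geq p_-\phi(A)$.
So $\phi$ is insertion tolerant, and it has at most one infinite cluster by~\cite{BKe,GKN}.

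Now let $A$ be increasing and local, and tile $\Lambda$ by cubes of a large fixed side. The measure $\phi^0_\Lambda$ lies stochastically between the product of the free measures
and the product of the wired measures on the tiles. So, except with probability $e^{-cL^d}$, the frequency of the translates of $A$ lies in $[\phi^0(A)-\eps,\phi^1(A)+\eps]$.
As before, this gives $\phi^0(A)\leq\phi(A)\leq\phi^1(A)$. Thus $\theta:=\phi(0\lra\infty)$ lies in $[\theta^0,\theta^1]$.

By the Gibbs property, each finite cluster has a uniform color given $\omega$. By ergodicity, the color $i$ of the infinite cluster, if there is one, is almost surely constant. Hence $\nu(S_0)=m(\theta,i)$.
\end{proof}

\subsection{Comparing averages at two scales}
For a finitely supported probability vector $\kappa$ on $\Z^d$, put
\[
\kappa S(x)=\sum_y\kappa(y)S_{x+y}\,,\qquad g(\kappa)=\sum_{y,z}\kappa(y)\kappa(z)G(y,z)\,.
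\]
Let $\kappa_r$ be uniform on $[0,r)^d$. Since $G$ vanishes at infinity, $g(\kappa_r)\to0$ as $r\to\infty$. For $L\in2R\N$, tile $\T_L$ by cubes of side $2R$, and
let $Q(x)$ be the cube containing $x$.

\begin{lemma}\label{lem:scales}
For each $\kappa$ there is $c>0$ such that, for all large $R$ and then all large $L\in2R\N$,
\begin{equation}\label{eq:scales}
\mu_L\Big(\sum_x|\kappa S(x)-m_{Q(x)}|^2\geq\frac{6q}\beta\,g(\kappa)L^d\Big)\leq\exp\big(-cL^d/R^2\big)\,.
\end{equation}
Consequently, every pure phase $\nu$ satisfies
\begin{equation}\label{eq:ir}
\nu\big[|\kappa S(0)-\nu(S_0)|^2\big]\leq\frac{6q}\beta\,g(\kappa)\,,
\end{equation}
and the set $\{(\beta,\theta):\theta\in\cT(\beta)\}$ is closed in $(0,\infty)\times[0,1]$.
\end{lemma}

\begin{proof}
Consider the linear operator $Df(x)=\sum_y\kappa(y)f(x+y)-(2R)^{-d}\sum_{y\in Q(x)}f(y)$ on $\R^{\T_L}$. It annihilates constants. Compare each of its two terms with $f(x)$, using the
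Poincar\'e inequality in a cube for the second. This gives $\|Df\|^2\leq\Gamma\langle f,-\Delta f\rangle$, where $\Gamma=C(\kappa)R^2$.
Thus the positive semidefinite matrix $H=DG_LD^*$ has norm at most $\Gamma$. Moreover, as $L\to\infty$,
\[
\Tr H\leq2\big(g(\kappa)+g(\kappa_{2R})+o(1)\big)L^d\leq\tfrac52\,g(\kappa)L^d\,,
\]
provided that $R$ is large.

Let $s=\beta/(2\Gamma)$, and let $Z$ be a standard Gaussian vector indexed by $\T_L\times\{1,\dots,q\}$. The operators act on each color separately.
Applying~\eqref{eq:gd} to $f=\sqrt s\,D^*Z$,
\[
\mu_L\big[e^{s\|DS\|^2/2}\big]=\E\,\mu_L\big[e^{\sqrt s\langle Z,DS\rangle}\big]\leq\E\,e^{s\langle Z,HZ\rangle/(2\beta)}
=\det(I-sH/\beta)^{-q/2}\leq e^{qs\Tr H/\beta}\,.
\]
The last step uses $-\log(1-u)\leq2u$ on $[0,\frac12]$. By Markov's inequality, the probability in~\eqref{eq:scales} is at most $\exp(-qs\,g(\kappa)L^d/(2\beta))$, as required.

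By~\eqref{eq:rn}, the event in~\eqref{eq:scales} has $\nu$-probability tending to $0$ as $L\to\infty$. The summands are bounded, and only $O(L^{d-1})$ of them
wrap around the torus. So the average over $x\in Q=[0,2R)^d$ of $\nu[|\kappa S(x)-m_Q|^2]$ is at most $6qg(\kappa)/\beta$. As $R\to\infty$ we have
$m_Q\to\nu(S_0)$ in $L^2$, which gives~\eqref{eq:ir}.

Finally, let $\nu_n$ be pure phases at $\beta_n\to\beta$ with $\nu_n(S_0)\to m$. Any limit point $\nu$ is a translation-invariant Gibbs measure at $\beta$, and it satisfies
$\nu[|\kappa_rS(0)-m|^2]\leq6qg(\kappa_r)/\beta$ for all $r$. Letting $r\to\infty$ shows that almost every ergodic component of $\nu$ has magnetization $m$.
\end{proof}

\subsection{Bad cubes are rare}
Fix $\eta>0$. A \emph{block} is a cube $x+[0,R)^d$ with $x\in(R\Z)^d$. A \emph{double block} is a cube of side $2R$ made of $2^d$ blocks.
A double block is \emph{good} if there is a single $m\in\cM$ such that $|m_B-m|\leq\eta$ for each of its blocks $B$. Otherwise it is \emph{bad}.

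\begin{lemma}\label{lem:bad}
Let $\eta,\delta>0$. For all large $R$ and then all large $L\in4R\N$, any $N$ distinct double blocks are all bad with $\mu_L$-probability at most $\delta^N$.
\end{lemma}

\begin{proof}
Define $\eps$ by $2^{d+2}\sqrt\eps=\eta$, and fix $r$ with $6qg(\kappa_r)/\beta<\eps/4$. For a double block $Q$, put
\[
V(Q)=\frac1{|Q|}\sum_{x\in Q}|\kappa_rS(x)-m_Q|^2\,,\qquad W(Q)=\frac1{|Q|}\sum_{x\in Q}\dist(\kappa_rS(x),\cM)^2\,.
\]
For a block $B\subset Q$, the average of $\kappa_rS$ over $B$ differs from $m_B$ by at most $C_dr/R$. Hence
\[
|m_B-m_Q|\leq2^{d/2}\sqrt{V(Q)}+C_dr/R\,,\qquad\dist(m_Q,\cM)\leq\sqrt{V(Q)}+\sqrt{W(Q)}\,.
\]
For large $R$, it follows that every bad $Q$ has $V(Q)+W(Q)>\eps$. If all the cubes $Q(x)$ of the tiling are bad, then
\[
\sum_x|\kappa_rS(x)-m_{Q(x)}|^2\geq\tfrac12\eps L^d\qquad\text{or}\qquad\sum_x\dist(\kappa_rS(x),\cM)^2\geq\tfrac12\eps L^d\,.
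\]
The first event has probability at most $\exp(-cL^d/R^2)$ by~\eqref{eq:scales}. By~\eqref{eq:ir}, every pure phase gives the local function $\dist(\kappa_rS(0),\cM)^2$ a mean of
at most $\eps/4$. So the second event has probability at most $e^{-cL^d}$ by~\eqref{eq:ld}. Neither constant depends on $R$. Therefore, for large $L$,
\[
\mu_L(\text{all cubes of the tiling are bad})^{(2R/L)^d}\leq\exp(-cR^{d-2})\,.
\]
The double blocks form $2^d$ translates of this tiling, and one of these contains at least $N/2^d$ of the given cubes. By~\eqref{eq:chess}, the probability in question is at most
$\exp(-cR^{d-2}N/2^d)$. This is at most $\delta^N$ for large $R$, because $d\geq3$.
\end{proof}

Call a block $B$ \emph{stray} if $\dist(m_B,\cM)>\eta$. The double block with the same lowest corner as a stray block is bad. So, given $\eps>0$, Lemma~\ref{lem:bad} with $2\delta^\eps\leq e^{-1}$
shows that for large $R$, large $L\in 4R\N$ and any set of $N$ blocks,
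\begin{equation}\label{eq:stray}
\mu_L(\text{at least }\eps N\text{ of these blocks are stray})\leq2^N\delta^{\eps N}\leq e^{-N}\,.
\end{equation}

\subsection{The cost of mixing two phases}
Suppose that $\cA\subset\cM$ satisfies $\dist(\cA,\cM\setminus\cA)>2\eta$. Call a block $B$ \emph{marked} if $\dist(m_B,\cA)\leq\eta$.
For $L\in4Rk\N$, tile $\T_L$ by $k^d$ cubes of side $L/k$, called \emph{cells}. Let $X_j$ be the fraction of marked blocks in cell $j$.

\begin{proposition}\label{prop:surface}
For every $\eps>0$ and all large $R$ there is $c_*>0$ such that, for every $k\geq1$ and all large $L\in4Rk\N$,
\[
\mu_L\big(\eps\leq X_j\leq1-\eps\text{ for all }j\big)\leq\exp(-c_*kL^{d-1})\,.
\]
\end{proposition}

\begin{proof}
View the blocks of each cell as the vertices of a grid $\{1,\dots,\ell\}^d$, where $\ell=L/(kR)$. In all there are $n^d$ blocks, where $n=L/R$. An edge of one of these
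grids \emph{disagrees} if exactly one of its ends is marked.

In a good double block, either all the blocks are marked or none is. Assign the edge between $B$ and a later neighbor to the double block with the same lowest corner as $B$.
At most $d$ edges are assigned to each double block. So by Lemma~\ref{lem:bad}, for any $\delta>0$ and large $R$, any set $F$ of edges satisfies
\begin{equation}\label{eq:peierls}
\mu_L(\text{all edges of }F\text{ disagree})\leq\delta^{|F|}\,.
\end{equation}

Say that two edges of a grid are adjacent if they lie on a common unit square. A \emph{contour} is a nonempty connected set $\gamma$ of edges which is the edge boundary of a subset of the grid.
Let $A_\gamma$ be the smaller of its two sides, and let $w(\gamma)=|A_\gamma|$. The isoperimetric inequality in the grid~\cite{BL} gives $w(\gamma)^{(d-1)/d}\leq C_d|\gamma|$. Hence, enlarging $C_d$,
\[
w(\gamma)\leq C_d|\gamma|^2\qquad\text{and}\qquad w(\gamma)\leq C_d\,\ell\,|\gamma|\,.
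\]

Each unit square contains an even number of disagreeing edges, and they all lie in one connected component of the set of disagreeing edges. The unit squares generate the cycles of the grid,
so each such component is a contour. Let $\mathcal F$ be the family of these components, over all cells. Within a cell, the indicator of the marked blocks equals $\sum_\gamma\one_{A_\gamma}$ modulo $2$,
up to a constant. In particular it is constant outside $\bigcup_\gamma A_\gamma$. So the event in the proposition implies that $\sum_{\gamma\in\mathcal F}w(\gamma)\geq\eps n^d$.

Let $t=1/(C_d\ell)$, so that $tw(\gamma)\leq|\gamma|$. Expand $\prod_{\gamma\in\mathcal F}(1+(e^{tw(\gamma)}-1))$ into a sum over subfamilies, which consist of disjoint contours, and apply~\eqref{eq:peierls}. This yields
\[
\log\mu_L\Big[\exp\Big(t\sum_{\gamma\in\mathcal F}w(\gamma)\Big)\Big]\leq\sum_{\text{contours }\gamma}\delta^{|\gamma|}\big(e^{tw(\gamma)}-1\big)
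\leq t\,n^d\sum_{u\geq1}u^2(C'_d\,\delta)^u\,,
\]
since the number of contours of size $u$ through a given edge is at most exponential in $u$. For small $\delta$, depending only on $\eps$ and $d$, the last sum is at most $\eps/2$.
Markov's inequality then bounds the probability by $\exp(-t\eps n^d/2)$. This is the claimed bound, with $c_*=\eps/(2C_dR^{d-1})$.
\end{proof}

\section{Slow mixing of Swendsen--Wang dynamics}\label{sec:sw}

\subsection{Coexisting phases: proof of Theorem~\ref{thm:sw}}
The set $\cT(\beta)$ is closed by Lemma~\ref{lem:scales}. As it is not an interval, there are pure phases $\nu_a,\nu_b$ with order parameters $a<b$ such that $\cT(\beta)\cap(a,b)=\emptyset$. Put
\[
\cA=\{m(\theta,i)\in\cM:\theta\geq b\}\,,\qquad\eta=(b-a)/10\,.
\]
By Lemma~\ref{lem:rays}, the largest coordinate of any point of $\cA$ exceeds that of any point of $\cM\setminus\cA$ by at least $(1-\frac1q)(b-a)>4\eta$.
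In particular, Proposition~\ref{prop:surface} applies.

The next claim rules out a jump over the bottleneck by the recoloring of a single large cluster. It is where we use $q\geq3$.

\begin{claim}\label{clm:recolor}
Consider the $q$ configurations obtained from $\sigma$ by giving all the vertices of a set $\cC$ one common color. If a block $B$ is stray in none of them, then it is marked in all of them or in none.
\end{claim}

\begin{proof}
The magnetizations of $B$ in these configurations are $w+u\,\mathbf e_i$ for $i=1,\dots,q$, where $u=|\cC\cap B|/|B|$. We may assume that $w_1\geq\dots\geq w_q$.
The largest coordinate of $w+u\,\mathbf e_i$ lies between $\max\{w_1,w_q+u\}$ and $w_1+u$. So it varies with $i$ by at most $\min\{u,w_1-w_q\}$.

The vector $w+u\,\mathbf e_2$ is within $\eta$ of $\cM$. By Lemma~\ref{lem:rays}, its second largest and smallest coordinates differ by at most $2\eta$. The former is at least $\min\{w_1,w_2+u\}$.
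The latter is at most $w_q$, since $q\geq3$. Hence $\min\{u,w_1-w_q\}\leq2\eta$.

On the other hand, the largest coordinate for a marked block exceeds that for an unmarked, non-stray block by more than $2\eta$. The claim follows.
\end{proof}

Fix $R$ so large that Proposition~\ref{prop:surface} holds with $\eps=\frac14$, that~\eqref{eq:stray} holds with $\eps=\frac1{12q}$, and that
\[
\nu_a(\text{a given block is marked})\leq\tfrac1{10}\,,\qquad\nu_b(\text{a given block is unmarked})\leq\tfrac1{10}\,.
\]
The last two conditions hold for large $R$ by the ergodic theorem. Define
\[
A_-=\{X_j\leq\tfrac13\text{ for all }j\}\,,\qquad A_+=\{X_j\geq\tfrac23\text{ for all }j\}\,.
\]
For fixed $k$, apply the ergodic theorem to the action of $(R\Z)^d$ on $\nu_a$. As $L\to\infty$, all the $X_j$ converge in $L^1$ to the same random variable, whose mean is at most $\frac1{10}$.
So $\nu_a(A_-)\geq\frac12$ for large $L$, and likewise $\nu_b(A_+)\geq\frac12$. By~\eqref{eq:rn}, there is a constant $C_0$, \emph{independent of $k$}, such that
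\begin{equation}\label{eq:crude}
\mu_L(A_\pm)\geq\exp(-C_0L^{d-1})\qquad\text{for large }L\,.
\end{equation}
Now fix an even $k$ with $c_*k\geq2C_0$, and let $L\in4Rk\N$ be large.

One of the disjoint sets $A_\pm$ has probability at most $\frac12$. We suppose that it is $A=A_-$; otherwise, replace $X_j$ by $1-X_j$ below. Let
$\partial A=A\cap\{X_j\geq\frac14\text{ for some }j\}$. A union bound over $j$ and the chessboard estimate~\eqref{eq:chess}, this time applied to the cells, give
\[
\mu_L(\partial A)\leq k^d\,\mu_L\big(\tfrac14\leq X_j\leq\tfrac13\text{ for all }j\big)^{1/k^d}\,\mu_L(A)^{1-1/k^d}\,.
\]
By Proposition~\ref{prop:surface}, \eqref{eq:crude} and the choice of $k$,
\begin{equation}\label{eq:boundary}
\mu_L(\partial A)\leq k^d\exp\big(-C_0L^{d-1}/k^d\big)\,\mu_L(A)\,.
\end{equation}

Let $(\sigma,\omega,\sigma')$ be one step of the stationary dynamics. Given $\omega$, the configurations $\sigma$ and $\sigma'$ are independent uniform colorings of its clusters. Order the vertices.
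For $0\leq t\leq L^d$, let $\sigma^t$ agree with $\sigma'$ on the clusters that meet the first $t$ vertices, and with $\sigma$ elsewhere. Given $\omega$, each $\sigma^t$ is again a uniform coloring, so it has law $\mu_L$.

If $\sigma\in A$ and $\sigma'\notin A$, then $\sigma^{t-1}\in A$ and $\sigma^t\notin A$ for some $t$. These two configurations differ only on the cluster $\cC$ of the $t$-th vertex.
Either $\sigma^{t-1}\in\partial A$, or at least a fraction $\frac1{12}$ of the blocks of some cell change their marks. In the second case, Claim~\ref{clm:recolor} shows that,
in one of the $q$ recolorings of $\cC$, at least a fraction $\frac1{12q}$ of the blocks of that cell are stray. Given $\omega$ and the colors outside $\cC$, the configuration $\sigma^{t-1}$ is uniform
among these recolorings. So by~\eqref{eq:stray}, the second case has probability at most $qk^d\exp(-(L/kR)^d)$. Altogether, by~\eqref{eq:crude} and~\eqref{eq:boundary},
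\[
\mathbb P(\sigma\in A,\ \sigma'\notin A)\leq L^d\Big(\mu_L(\partial A)+qk^de^{-(L/kR)^d}\Big)\leq e^{-cL^{d-1}}\mu_L(A)\,.
\]
The theorem follows from~\eqref{eq:cond}.\qed

\subsection{High dimensions: proof of Corollary~\ref{cor:highd}}
The argument is the mean-field comparison of Biskup and Chayes~\cite{BC}. We include it because we need its conclusion for every pure phase, which~\eqref{eq:ir} allows.
Parametrize by $J=2d\beta$. The mean-field critical point $J_c=2(q-1)\log(q-1)/(q-2)$ satisfies $J_c<q$ for $q\geq3$. Fix $J_1\in(J_c,q)$, and let $J\leq J_1$.
Here constants do not depend on $d$, and $o(1)$ refers to $d\to\infty$.

Let $\kappa$ be uniform on the neighbors of $0$, and write $\bar S=\kappa S(0)$. Then $g(\kappa)=I_d/(2d)$, where $I_d=o(1)$ is the expected number of returns of simple random walk on $\Z^d$ to its starting point.
By~\eqref{eq:ir}, a pure phase $\nu$ with magnetization $m=m(\theta,i)$ satisfies
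\begin{equation}\label{eq:nbr}
\nu\big[|\bar S-m|^2\big]\leq6qI_d/J\,.
\end{equation}
The Gibbs property at the origin reads $m=\nu[\Phi(J\bar S)]$, where $\Phi(h)_j=e^{h_j}/\sum_le^{h_l}$ is $1$-Lipschitz. Moreover $\Phi(Jm)=m(f_J(\theta),i)$, where
\[
f_J(\theta)=\frac{e^{J\theta}-1}{e^{J\theta}+q-1}\,.
\]
Hence $|\theta-f_J(\theta)|\leq C\sqrt{I_d}$. Since $f_J\leq f_{J_1}$ and $f_{J_1}'(0)=J_1/q<1$, there are $a_0,c>0$ such that $\theta-f_J(\theta)\geq c\theta$ on $[0,a_0]$. Thus, for some $\eps_d=o(1)$,
\begin{equation}\label{eq:gap}
\cT\cap(\eps_d,a_0)=\emptyset\qquad\text{for all }J\leq J_1\,.
\end{equation}
Call a pure phase \emph{low} if $\theta\leq\eps_d$, and \emph{high} if $\theta\geq a_0$. For $J\leq\frac12$ all phases are low, since $p<1/(2d-1)$ and so $\theta^1=0$.

Suppose that a low phase exists at every $J\leq J_1$. Let $\psi(J)$ be the pressure, that is, the limit of $L^{-d}$ times the logarithm of the partition function. Then $\psi(0)=\log q$, and for almost every $J$ we have
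$\psi'(J)=\frac12\nu[S_0\cdot\bar S]$ for all pure phases $\nu$. For a low phase, \eqref{eq:nbr} gives $\nu[S_0\cdot\bar S]\leq\frac1q+\eps_d^2+\sqrt{6qI_d/J}$. Integrating,
\[
\psi(J_1)\leq\log q+\frac{J_1}{2q}+o(1)\,.
\]
On the other hand, the variational principle applied to the product measure with marginal $m=m(\frac{q-2}{q-1},1)$ gives
\[
\psi(J_1)\geq-\sum_jm_j\log m_j+\frac{J_1}2|m|^2=\log q+\frac{J_1}{2q}+\frac{(q-2)^2}{2q(q-1)}(J_1-J_c)\,.
\]
For large $d$ this is a contradiction, so a high phase exists at some $J\in[\frac12,J_1]$.

The values of $J\in[\frac12,J_1]$ that admit a low phase, and those that admit a high phase, thus form two nonempty sets. These sets are closed by Lemma~\ref{lem:scales}, and they cover the interval by~\eqref{eq:gap}.
So they meet at some $J=2d\beta_t$. At $\beta_t$, low and high phases coexist and $\cT(\beta_t)$ is not an interval. Theorem~\ref{thm:sw} now applies.\qed

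\section{Slow mixing and slab percolation in the ordered regime}\label{sec:ordered}

Let $\beta>\beta_c$, so that $\theta^0>0$. By Lemma~\ref{lem:rays}, $\cM$ is the union of the sets $\cA_i=\{m(\theta,i)\in\cM\}$, and these are at mutual distance at least $\sqrt2\,\theta^0$.
Take $\eta=\theta^0/2$, and say that a block $B$ \emph{has color $i$} if $\dist(m_B,\cA_i)\leq\eta$. Every block either is stray or has exactly one color. Let $X^i$ be the fraction of blocks in $\T_L$ that have color $i$.

Let $\eps=\min\{\frac1{2q},\frac13\cdot18^{-d}\}$. If all the $X^i$ are below $\eps$, then at least half of the blocks are stray. Apply~\eqref{eq:stray}, and Proposition~\ref{prop:surface} with $k=1$ to each $\cA_i$.
For a suitable $R$ and all large $L\in4R\N$, we obtain
\begin{equation}\label{eq:dominant}
\mu_L\big(\max_iX^i\leq1-\eps\big)\leq e^{-cL^{d-1}}\,.
\end{equation}

\subsection{Glauber dynamics: proof of Theorem~\ref{thm:glauber}}
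Let $A=\{X^1>\frac12\}$. By symmetry and~\eqref{eq:dominant}, we have $\frac1q-o(1)\leq\mu_L(A)\leq\frac1q$. One update affects one block, so the chain can leave $A$ only from a configuration with
$\frac12<X^1\leq\frac12+(R/L)^d$. Such configurations belong to the event in~\eqref{eq:dominant}. The theorem follows from~\eqref{eq:cond}.\qed

\subsection{Disconnection under free boundary conditions}
We next transfer~\eqref{eq:dominant} to the free FK measure. The crude comparison~\eqref{eq:rn} loses too much, but the loss is of smaller order when the infinite-volume measure is unique.

\begin{lemma}\label{lem:bc}
Suppose that $\phi^0=\phi^1$. Uniformly over nonempty decreasing events $D$ that depend on $E(\Lambda_{3n})$,
\[
\phi^0_{\Lambda_{8n}}(D)\leq e^{o(n^{d-1})}\,\phi^1_{\Lambda_{8n}}(D)\,.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_{5n}$, and call the edges of $E(\Lambda_{8n})\setminus E(\Lambda)$ \emph{exterior}. The open exterior edges, together with the boundary condition on $\partial\Lambda_{8n}$,
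induce a partition $\xi$ of $\partial\Lambda$. Let $|\xi|$ be its number of classes. The conditional probability of $D$ given the exterior edges is $F(\xi)=\phi^\xi_\Lambda(D)$, which decreases as $\xi$ gets coarser.
If $\xi'$ is coarser than $\xi$, then the two cluster counts differ by an amount in $[0,|\xi|-|\xi'|]$. Hence $F(\xi)\leq q^{|\xi|-|\xi'|}F(\xi')$.

Let $\omega^-\leq\omega^+$ be coupled samples of the free and wired measures on the annulus $E(\Lambda_{8n})\setminus E(\Lambda_{3n})$, and let $\xi^-,\xi^+$ be the partitions they induce.
On the annulus, $\phi^0_{\Lambda_{8n}}(\cdot\mid D)$ dominates $\omega^-$, while $\phi^1_{\Lambda_{8n}}$ is dominated by $\omega^+$.
Note that $\phi^0_{\Lambda_{8n}}[1/F(\xi)\mid D]=1/\phi^0_{\Lambda_{8n}}(D)$. So Jensen's inequality gives
\begin{align*}
\log\phi^0_{\Lambda_{8n}}(D)&\leq\phi^0_{\Lambda_{8n}}[\log F(\xi)\mid D]\leq\E\log F(\xi^-)\,,\\
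\log\phi^1_{\Lambda_{8n}}(D)&\geq\phi^1_{\Lambda_{8n}}[\log F(\xi)]\geq\E\log F(\xi^+)\,.
\end{align*}
It therefore suffices to show that $\E|\xi^-|-\E|\xi^+|=o(n^{d-1})$.

Consider the clusters formed by the open exterior edges that meet $\partial\Lambda$, including isolated vertices of $\partial\Lambda$. Call such a cluster \emph{small} if it has at most $K$ vertices.
The number of small clusters is a sum over $x\in\partial\Lambda$ of bounded functions of the edges within distance $K$ of $x$. For $x$ at distance at most $n$ from $\partial\Lambda$, the laws of $\omega^\pm$ near $x$ are sandwiched
between $\phi^0_{\Lambda_n(x)}$ and $\phi^1_{\Lambda_n(x)}$. So they converge locally to $\phi^0=\phi^1$, uniformly in $x$. Hence the expected numbers of small clusters in $\omega^-$ and $\omega^+$ differ by $o(n^{d-1})$.
Each small cluster of $\omega^+$ gives its own class of $\xi^+$. It remains to bound the number of clusters of $\omega^-$ that are not small.

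Fix $a<h-1$. At most $Chn^{d-1}/K$ of these clusters are contained in $\Lambda_{5n+h}$. The others meet $\partial\Lambda_{5n+h}$, which we cover by $C(n/a)^{d-1}$ boxes $\Lambda_a(y)$ centered on it.
If $\Lambda_a(y)$ meets two of them, then the configuration in $\Lambda_{h-1}(y)$ has two distinct clusters joining $\Lambda_a(y)$ to $\partial\Lambda_{h-1}(y)$. Let $u(a,h)$ be the $\phi^0$-probability of this event.
Since the infinite cluster is unique, $u(a,h)\to0$ as $h\to\infty$. We conclude that
\[
\limsup_{n\to\infty}\frac{\E|\xi^-|-\E|\xi^+|}{n^{d-1}}\leq C\Big(\frac hK+\frac{1+|\Lambda_a|\,u(a,h)}{a^{d-1}}\Big)\,.
\]
Let $K\to\infty$, then $h\to\infty$, and then $a\to\infty$.
\end{proof}

\begin{proposition}\label{prop:disc}
Suppose that $p>p_c$ and $\phi^0=\phi^1$. There is $c>0$ such that, for all large $n$ and all $1\leq\ell\leq n$,
\[
\phi^0_{\Lambda_{9n}}(\Lambda_\ell\nlra\partial\Lambda_n)\leq\exp(-c\,\ell^{d-1})\,.
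\]
\end{proposition}

\begin{proof}
Let $D=\{\Lambda_n\nlra\partial\Lambda_{3n}\}$. Choose $L\in4R\N$ with $17n\leq L\leq18n$, and consider the coupled pair $(\sigma,\omega)$ on $\T_L$. At least a fraction $18^{-d}$ of the blocks lie inside $\Lambda_n$,
and at least half of the blocks are disjoint from $\Lambda_{3n}$.

Obtain $\tilde\sigma$ from $\sigma$ by adding $1$ modulo $q$ to the color of each cluster that meets $\Lambda_n$. Given $\omega$ this is again a uniform coloring, so $\tilde\sigma$ has law $\mu_L$. On $D$, it agrees with $\sigma$ outside $\Lambda_{3n}$.
Suppose that $D$ occurs and that both $\sigma$ and $\tilde\sigma$ satisfy $\max_iX^i>1-\eps$. The outer blocks force the two dominant colors to be equal. Since $2\eps<18^{-d}$, some block inside $\Lambda_n$ then has the same color in
$\sigma$ and in $\tilde\sigma$, which is impossible. So by~\eqref{eq:dominant}, the event $D$ has probability at most $2e^{-cL^{d-1}}$ on the torus. As $D$ is decreasing, the same bound holds under $\phi^1_{\Lambda_{8n}}$. By Lemma~\ref{lem:bc},
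\begin{equation}\label{eq:freeD}
\phi^0_{\Lambda_{8n}}(D)\leq e^{-cn^{d-1}}\qquad\text{for large }n\,.
\end{equation}

Now cover $\partial\Lambda_n$ by at most $C_d(n/\ell)^{d-1}$ boxes $\Lambda_\ell(x)$ with $x\in\partial\Lambda_n$. If $\Lambda_\ell(x)\nlra\partial\Lambda_n(x)$ for each of them, then $D$ occurs.
These events are decreasing and $\Lambda_{8n}\subset\Lambda_{9n}(x)$. So FKG and monotonicity in the domain give
\[
\phi^0_{\Lambda_{9n}}(\Lambda_\ell\nlra\partial\Lambda_n)^{C_d(n/\ell)^{d-1}}\leq\phi^0_{\Lambda_{8n}}(D)\,.
\]
Together with~\eqref{eq:freeD}, this proves the proposition.
\end{proof}

\subsection{Slab percolation: proof of Theorem~\ref{thm:slab}}
Let $p'>p_c$. Choose $p\in(p_c,p')$ at which $\phi^0=\phi^1$, and let $\gamma$ be the Bernoulli$(\eps)$ percolation of~\eqref{eq:sprinkle}; from here on $\eps$ denotes its parameter.
Put $\ell=\lceil(\log n)^{2/3}\rceil$. Since $d\geq3$, we have $\ell^{d-1}\gg\log n$, whereas $\eps^{4d\ell}=n^{-o(1)}$. Define the increasing event
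\[
\cE=\big\{\Lambda_\ell(x)\lra\partial\Lambda_{4n}(x)\text{ in }\omega\text{, for all }x\in\Lambda_{2n}\big\}\,.
\]
It depends only on $E(\Lambda_{6n})$. By Proposition~\ref{prop:disc} and a union bound,
\begin{equation}\label{eq:E}
\phi^0_{\Lambda_{38n},p}(\cE)\to1\qquad\text{as }n\to\infty\,.
\end{equation}
Call a cluster of $\omega\cap E(\Lambda_{2n})$ \emph{long} if it meets $\partial\Lambda_{2n}$. Let $\cU$ be the event that all long clusters that meet $\Lambda_n$ are connected to one another in $(\omega\cup\gamma)\cap E(\Lambda_{2n})$.
The following is a version of the argument of~\cite{BT,Sev}.

\begin{lemma}\label{lem:merge}
Uniformly over $\omega\in\cE$, the probability of $\cU$ under $\gamma$ tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $w=\lfloor\sqrt n\rfloor$, and let $V_i=\Lambda_{2n-iw}$ for $0\leq i\leq w$. Then $V_w\supset\Lambda_n$. At stage $i$, reveal $\gamma$ on $E(\Lambda_{2n})\setminus E(V_i)$. Put two long clusters in the same \emph{class} if they are
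connected in $\Lambda_{2n}$ by $\omega$ and the revealed edges of $\gamma$. A class meets a set if one of its long clusters does. Let $u_i$ be the number of classes that meet $V_i$ at stage $i$.

Condition on stage $i$. Call a class \emph{deep} if it meets $V_{i+1}$, and let $u'$ be the number of deep classes. Clearly $u_{i+1}\leq u'$. Suppose that $u'\geq2$, and fix a deep class $\cC$.
Consider the connected sets $\partial\Lambda_\rho$ for $\rho=2n-iw-10\ell j$, with $1\leq j\leq w/(10\ell)-1$. Each of them meets both $\cC$ and another deep class. By $\cE$, for each $x\in\partial\Lambda_\rho$ the box $\Lambda_\ell(x)$ meets
some long cluster. By connectedness, there is thus an $x\in\partial\Lambda_\rho$ such that $\Lambda_{\ell+1}(x)$ meets both $\cC$ and another class. This box contains a path of at most $4d\ell$ edges joining the two.

These paths lie in $E(V_i)\setminus E(V_{i+1})$, and they are disjoint for different $j$. So the probability that $\cC$ does not merge, at stage $i+1$, with another class that meets $V_i$ is at most
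\[
(1-\eps^{4d\ell})^{w/(10\ell)-2}\leq\exp(-n^{1/3})\,.
\]
By a union bound, with probability $1-o(1)$ every deep class merges in this way at every stage with $u'\geq2$. At such a stage,
\[
u_{i+1}\leq\min\{u',\,u_i-u'/2\}\leq\tfrac23u_i\,.
\]
Hence $u_{i+1}\leq\max\{1,\frac23u_i\}$ for all $i$. Since $u_0\leq|\Lambda_{2n}|$, we get $u_w\leq1$, which implies $\cU$.
\end{proof}

Let $\mathsf S=\mathsf S(38n,N)$ with $N\geq38n$, and sample $\omega\sim\phi^0_{\mathsf S,p}$ and $\gamma$ independently. Consider the sites $z\in\{0\}^{d-2}\times(n\Z)^2$ with $\Lambda_{38n}(z)\subset\mathsf S$.
They form a two-dimensional square grid. Declare $z$ \emph{open} if the translate of $\cE\cap\cU$ by $z$ occurs.

Given the edges outside $\Lambda_{38n}(z)$, the law of $\omega$ in this box dominates the free measure. So by~\eqref{eq:E} and Lemma~\ref{lem:merge}, the site $z$ is open with conditional probability $1-o(1)$
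given the states of all sites at distance more than $44n$ from it, uniformly in $N$. By~\cite{LSS}, the open sites dominate a Bernoulli site percolation whose density tends to $1$ as $n\to\infty$.
Fix $n$ large. By the usual Peierls argument, any two sites of the grid are then joined by a path of open sites with probability at least $\frac12$.

For an open site $z$, let $\cC(z)$ be the cluster of $\omega\cup\gamma$ that contains all the paths of $\omega$ from $\Lambda_n(z)$ to $\partial\Lambda_{2n}(z)$. It exists by $\cE$ and $\cU$. Let $z,z'$ be neighboring open sites,
and let $x$ be a vertex closest to their midpoint. By $\cE$, the configuration $\omega$ has a path from $\Lambda_\ell(x)\subset\Lambda_n(z)\cap\Lambda_n(z')$ to $\partial\Lambda_{4n}(x)$. This path meets both
$\partial\Lambda_{2n}(z)$ and $\partial\Lambda_{2n}(z')$, so $\cC(z)=\cC(z')$. By~\eqref{eq:sprinkle}, it follows that
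\[
\phi^0_{\mathsf S,p'}\big(\Lambda_n\lra\Lambda_n(z)\big)\geq\tfrac12\qquad\text{for every site }z\text{ of the grid.}
\]
Each $x\in\mathsf S$ lies in $\Lambda_{40n}(z)$ for some such $z$. By FKG, we may in addition open all the edges of $\mathsf S$ in $\Lambda_n\cup\Lambda_{40n}(z)$, at a cost that does not depend on $N$ or $x$.
Thus $\phi^0_{\mathsf S,p'}(0\lra x)\geq c>0$ for all $N\geq38n$ and $x\in\mathsf S$. The finitely many smaller values of $N$ only affect $c$. Hence $\hat p_c\leq p'$, and since $p'>p_c$ was arbitrary, $\hat p_c=p_c$.\qed

\end{document}
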